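\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
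\numberwithin{equation}{theorem}

\title[Generic smoothness of Mori fibre spaces]
{Failure of generic smoothness for Mori fibre spaces in superexponential characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every characteristic $p\leq n^{n-o(n)}$, we construct a smooth projective
variety with a Mori fibre space structure of relative dimension $n$ whose
fibres are all singular. The fibres are hypersurfaces, and for such fibrations
this range of characteristics is asymptotically the largest possible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In characteristic $p>0$, a morphism between smooth varieties can have only
singular fibres. For fibrations in curves, Tate's theorem \cite{Tat52} confines
this behaviour to primes that are at most linear in the genus. A similar
confinement is expected for the fibrations of the minimal model program; see
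the introductions of \cite{PW22} and \cite{JW21}. This raises the following
question.

\begin{question}\label{q-main}
Let $f\colon X\to B$ be a Mori fibre space of relative dimension $n$, with $X$
smooth. How large must $p$ be, in terms of $n$, to force a general fibre of $f$
to be smooth?
\end{question}

The results in the literature include the following.
\begin{enumerate}
\item[(I)] For $n=1$, only $p=2$ has to be excluded. For $n=2$, Patakfalvi and
Waldron \cite{PW22} proved that $p\geq 11$ suffices. Smaller primes are studied
in \cite{FS20} and \cite{BT22}.
\item[(II)] In arbitrary dimension, the standard examples are the hypersurfaces
$\sum t_ix_i^p=0$ (see \cite{Sch10}, \cite{JW21}), which are Fano only if
$p\leq n+1$. In the other direction, \cite{PW22} and \cite{JW21} restrict
non-normal and non-reduced fibres once $p$ exceeds a linear function of $n$.
\end{enumerate}

\noindent
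We show that no polynomial bound, and not even an exponential one, is enough in
Question \ref{q-main}. This is so even if $X$ is projective and $B$ is a curve.

\begin{theoremA}[Theorem \ref{t-main}]\label{tA-main}
There are constants $C,n_0>0$ with the following property. Let $n\geq n_0$, and
let $k$ be an algebraically closed field of characteristic
\[
0<p\leq n^{\,n-C\sqrt{n\log n}}.
\]
Then there exist a smooth projective variety $X$ of dimension $n+1$ over $k$
and a Mori fibre space $f\colon X\to E$ onto an elliptic curve such that every
closed fibre of $f$ is a singular hypersurface in $\bP^{n+1}$.
\end{theoremA}

Exponentially large primes occur already for fibres of degree three.

\begin{theoremA}[Theorem \ref{t-cubic}]\label{tA-cubic}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let
$n\geq 12\log_2p+10$. Then there exist a smooth projective variety $X$ of
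dimension $n+1$ over $k$ and a Mori fibre space $f\colon X\to E$ onto an
elliptic curve such that every closed fibre of $f$ is a singular cubic
hypersurface.
\end{theoremA}

An elementary degree count shows that both theorems are close to the truth.

\begin{theoremA}[Corollary \ref{c-upper}]\label{tA-upper}
Let $V$ be a regular Fano complete intersection of dimension $n\geq1$ in a
projective space over a field of characteristic $p$. Then $V$ is smooth in each
of the following cases:
\begin{enumerate}
\item $V$ is a hypersurface and $p>(n+1)n^n$;
\item $V$ is a cubic hypersurface and $p>3\cdot 2^n$;
\item $p>(2n)^n$.
\end{enumerate}
\end{theoremA}

Let $P(n)$ be the largest characteristic in which generic smoothness fails for
a Mori fibre space whose total space is smooth and whose generic fibre is a
hypersurface of dimension $n$. Theorem \ref{tA-main}, Theorem \ref{tA-upper}
and Bertrand's postulate give
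\[
P(n)=\bigl((1+o(1))\,n\bigr)^n .
\]
This answers Question \ref{q-main} asymptotically for hypersurface fibrations.
For arbitrary Mori fibre spaces we obtain the lower bound only: we prove no
upper bound beyond complete intersections.

The primes are large in low dimension too. There is a smooth projective
fourfold in characteristic $61$ which is fibred in singular quartic threefolds
(Example \ref{e-Klein}).

\subsection{Overview of the proofs}

Theorems \ref{tA-main} and \ref{tA-cubic} share a geometric part, which turns
certain systems of polynomials into fibrations. What remains is the
combinatorial problem of finding such a system with few variables for a given
prime.

\subsubsection{Sketch of the construction of the fibrations}
Let $g$ be a form of degree $d$ which is invariant under a diagonal action of
$\mu_p$. Twisting $\{g=0\}$ by a nontrivial $\mu_p$-torsor over an ordinary
elliptic curve $E$ gives a fibration over $E$. Its total space can be smooth at
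singular points of the fibres. This device is classical: it produces
quasi-hyperelliptic surfaces \cite{BM76}, and such contracted products are
studied in \cite{FM26}.

Applied to the Klein form $\sum x_i^{d-1}x_{i+1}$, the device works for
suitable prime factors of $(1-d)^{n+2}-1$. These numbers also govern the prime
orders of automorphisms of smooth complex hypersurfaces \cite{GL13}. To reach
an arbitrary prime, we have to allow forms $g$ for which the total space is
singular. We then add variables $y_j$, taking values in an ample line bundle on
$E$, and consider an equation of the shape
\[
g(x)+\sum_j y_jq_j(x)+(\text{general terms of degree}\geq2\text{ in }y).
\]
The middle term, as in the Cayley trick, removes the singular points at which
some $q_j$ is nonzero. The ampleness of the $y_j$ lets us apply Bertini's
theorem away from $\{y=0\}$. See Section \ref{s-twist}.

\subsubsection{Sketch of the proof of Theorem \ref{tA-main}}
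We take $g$ to be a Delsarte polynomial, that is, we use as many monomials as
variables. Most of the monomials are arranged in chains $x_i^{d-1}x_{i+1}$.
Each step of a chain multiplies the $\mu_p$-weight by $1-d$, which is the
source of the growth $n^n$ when $d$ is close to $n$. The chains are linked in a
cycle. Each link changes the weight by an adjustable amount, which plays the
role of a digit, and we choose the digits so that the cycle closes up modulo
$p$ but not modulo $p^2$. The unwanted singularities involve only
$O(\sqrt{n\log n})$ variables, so few of the $y_j$ are needed. See Section
\ref{s-main}.

\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item Except in Section \ref{s-upper}, the ground field $k$ is algebraically
closed of characteristic $p>0$.
\item A projective morphism $f\colon X\to B$ from a smooth variety is a
\emph{Mori fibre space} if $f_*\cO_X=\cO_B$, $\dim B<\dim X$, $-K_X$ is
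$f$-ample, and $\rho(X/B)=1$.
\item For variables $x_0,\dots,x_N$ and $m\in\Z_{\geq0}^{N+1}$, we write
$x^m=\prod x_i^{m_i}$. We set $\one:=(1,\dots,1)\in k^{N+1}$.
\item Fix $w\in\Z^{N+1}$. The \emph{weight} of $x^m$ is the integer
$w(x^m):=w\cdot m$. A form is \emph{semi-invariant of weight $\nu$} if all its
monomials have weight congruent to $\nu$ modulo $p$. It is \emph{invariant} if
this holds with $\nu=0$.
\item For an invariant form $g=\sum c_mx^m$, we set
\[
g^\sharp:=\sum_m\frac{w\cdot m}{p}\,c_mx^m\in k[x_0,\dots,x_N].
\]
This depends on $w$ modulo $p^2$.
\end{enumerate}

\subsection{Standard results}\label{ss-facts}

The proofs rely on the following facts.

\begin{enumerate}
\item[(F1)] If $U$ is a smooth variety over $k$ and $U\to\bP^M$ is unramified,
then the inverse image of a general hyperplane is smooth
\cite[Th\'eor\`eme 6.10]{Jou83}.
\item[(F2)] If $V\subseteq\bP^{n+1}_k$ is any hypersurface with $n\geq3$, then
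$\Pic V$ is generated by $\cO_V(1)$ \cite[Expos\'e XII, Corollaire 3.7]{SGA2}.
\item[(F3)] Let $V$ be a scheme of finite type over a field $K$. If $V$ is
regular at a point whose residue field is separable over $K$, then $V$ is
smooth over $K$ at that point \cite[Tag 00TV]{Stacks}.
\item[(F4)] Let $Z$ be an integral scheme of finite type over a field $K$ of
characteristic $p$. The irreducible components of $Z_{\overline K}$ all have
the same multiplicity. It is a power of $p$, and it equals $1$ exactly when the
function field of $Z$ is separable over $K$ (see \cite[Section 9.1]{BLR90}).
\end{enumerate}

\section{Hypersurface bundles over an elliptic curve}\label{s-twist}

This section reduces the construction of our fibrations to a problem about
polynomials (Theorem \ref{t-twist}).

\begin{definition}\label{d-adm}
An \emph{admissible system} of degree $d$ in the variables $x_0,\dots,x_N$
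consists of a vector $w\in\Z^{N+1}$, a nonzero invariant form $g$ of degree
$d$, and semi-invariant forms $q_1,\dots,q_r$ of degree $d-1$, where $r\geq0$,
subject to two conditions.
\begin{enumerate}
\item[(A)] The forms $g$, $\partial g/\partial x_i$ and $q_j$ all vanish at
$\one$.
\item[(B)] The forms $g$, $\partial g/\partial x_i$, $q_j$ and $g^\sharp$ have
no common zero in $k^{N+1}\setminus\{0\}$.
\end{enumerate}
Its \emph{size} is the integer $N+1+2r$.
\end{definition}

\begin{theorem}\label{t-twist}
Let $n\geq3$ and $3\leq d\leq n+1$. Suppose that there is an admissible system
of degree $d$ and size at most $n+2$. Let $E$ be an ordinary elliptic curve.
Then there exist a smooth projective variety $X$ and a Mori fibre space
$f\colon X\to E$ such that every closed fibre is a singular hypersurface of
degree $d$ in $\bP^{n+1}$.
\end{theorem}

\begin{proof}
Let $(w,g,q_1,\dots,q_r)$ be the system, and let $q_j$ have weight
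$\nu_j\in\Z$.

\medskip\noindent
\textbf{Step 1.} \emph{A line bundle of order $p$.}

As $E$ is ordinary, it carries a line bundle $\cP$ of order $p$. Fix an
isomorphism $\cP^{p}\simeq\cO_E$. A local generator $\sigma$ of $\cP$ gives a
local unit $t:=\sigma^p$. Replacing $\sigma$ by $v\sigma$ replaces $t$ by
$v^pt$, so the forms $dt/t$ glue to a regular one-form on $E$.

Suppose that this form is zero. Then each $t$ is the $p$-th power of a unit, so
$\cP$ has local generators with $\sigma^p=1$. Such generators are unique, and
therefore glue to a trivialisation of $\cP$, a contradiction. A nonzero regular
one-form on $E$ has no zeros. Hence $dt$ vanishes nowhere on its domain.

\medskip\noindent
\textbf{Step 2.} \emph{The equation of $X$.}

Choose a line bundle $\cA$ of degree $3$ on $E$, and set
\[
\cE_0:=\bigoplus_{i=0}^N\cP^{-w_i},\qquad
\cE:=\cE_0\oplus\cA^{\oplus(n+1-N)},\qquad
\pi\colon W:=\Proj_E\Sym\cE\to E.
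\]
Then $W$ is a $\bP^{n+1}$-bundle. The copies of $\cA$ define sections
\[
y_1,\dots,y_{n+1-N}\in H^0(W,\cO_W(1)\otimes\pi^*\cA^{-1}),
\]
and there are at least $2r$ of them by the assumption on the size. Let
$Y\subseteq W$ be their common zero locus (so $Y=W$ if there are none). Locally
on $E$, we use the generators $x_i:=\sigma^{-w_i}$ as the remaining homogeneous
coordinates.

For a semi-invariant form $\varphi=\sum c_mx^m$ of weight $\nu$, put
\[
\widetilde\varphi:=\sigma^{\nu}\otimes\sum_mc_m\,t^{(w\cdot m-\nu)/p}\,x^m .
\]
No term changes when $\sigma$ is replaced by $v\sigma$. Thus
$\widetilde\varphi$ is a global section of
$\cO_W(\deg\varphi)\otimes\pi^*\cP^{\nu}$.

The line bundle $\cA\otimes\cP^{-\nu_j}$ has degree $3$, so it has two sections
$\alpha_j,\beta_j$ without a common zero. Set
\[
F_0:=\widetilde g+\sum_{j=1}^r\widetilde q_j\,(\alpha_jy_{2j-1}+\beta_jy_{2j})
\in H^0(W,\cO_W(d)).
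\]
Let $\Lambda:=H^0(W,\mathcal I_Y^2(d))$, take a general $H\in\Lambda$, and
define
\[
F:=F_0+H,\qquad X:=\{F=0\}\subseteq W,\qquad f:=\pi|_X .
\]

\medskip\noindent
\textbf{Step 3.} \emph{$X$ is smooth outside $Y$.}

The bundle $\Sym^{d-2}\cE\otimes\cA$ is a direct sum of line bundles of degree
at least $3$, each of which is very ample. Since $d\geq3$, it follows that
$M:=\cO_W(d-2)\otimes\pi^*\cA$ is very ample. Given a point of $W\setminus Y$,
choose $l$ and $\gamma\in H^0(E,\cA)$ so that $\gamma y_l^2$ is nonzero there.
We have
\[
\gamma y_l^2\cdot H^0(W,M)\subseteq\Lambda .
\]
Hence the linear system $kF_0+\Lambda$ has no base points on $W\setminus Y$ and
defines an unramified morphism there. Up to a scalar, its general member is
$F_0+H$ with $H$ general. By (F1), $X\setminus Y$ is smooth.

\medskip\noindent
\textbf{Step 4.} \emph{$X$ is smooth along $Y$, and every closed fibre of $f$
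is singular.}

Consider a closed point of $Y$ over $\xi\in E$, with homogeneous coordinates
$(x,0)$. Trivialise $\cP$ and $\cA$ near $\xi$, and put
\[
\tau:=t(\xi)^{1/p}\in k^\times,\qquad u_i:=\tau^{w_i}x_i .
\]
As $H$ vanishes to order two along $Y$, at this point we have $F=g(u)$ and
\begin{equation}\label{e-dF}
\begin{split}
dF={}&g^\sharp(u)\,\frac{dt}{t}
+\sum_{i=0}^N\tau^{w_i}\frac{\partial g}{\partial x_i}(u)\,dx_i\\
&+\sum_{j=1}^r\tau^{-\nu_j}q_j(u)
\bigl(\alpha_j(\xi)\,dy_{2j-1}+\beta_j(\xi)\,dy_{2j}\bigr).
\end{split}
\end{equation}
By Step 1, the differentials $dt$, $dx_i$, $dy_l$ are linearly independent.
Moreover, $(\alpha_j(\xi),\beta_j(\xi))\neq(0,0)$ for each $j$. So condition
(B) says that $F$ and $dF$ do not both vanish. Therefore $X$ is smooth along
$Y$.

The restriction of $F$ to $\pi^{-1}(\xi)$ is nonzero because $g\neq0$. Thus
$X_\xi$ is a hypersurface of degree $d$, and $f$ is flat. The differential of
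this restriction is obtained by dropping the first term of \eqref{e-dF}. By
(A), the point with $u=\one$ is a singular point of $X_\xi$.

\medskip\noindent
\textbf{Step 5.} \emph{$f$ is a Mori fibre space.}

Since $\pi_*\cO_W(-d)=R^1\pi_*\cO_W(-d)=0$, we have $f_*\cO_X=\cO_E$. In
particular, the smooth scheme $X$ is connected. By adjunction, $-K_X$ restricts
to $\cO(n+2-d)$ on each fibre, so it is $f$-ample.

Let $L$ be a line bundle on $X$. By (F2), we have
$L|_{X_\xi}\simeq\cO(m_\xi)$ for some $m_\xi\in\Z$. The intersection number
$L\cdot\cO_X(1)^{n-1}\cdot X_\xi=m_\xi d$ does not depend on $\xi$. Hence $L$
is numerically equivalent over $E$ to a power of $\cO_X(1)$, and
$\rho(X/E)=1$.
\end{proof}

For special primes, the forms $q_j$ are not needed.

\begin{example}\label{e-Klein}
Let $n\geq3$ and $3\leq d\leq n+1$. Assume that $p\nmid d$ and that $p$ divides
$(1-d)^{n+2}-1$ exactly once. With $x_{n+2}:=x_0$, set
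\[
w_i:=(1-d)^i\quad(0\leq i\leq n+1),\qquad
g:=\sum_{i=0}^{n+1}(1-d)^{-i}x_i^{d-1}x_{i+1}.
\]
All monomials have weight $0$, except the last, whose weight is
$1-(1-d)^{n+2}$. So $g^\sharp$ is a nonzero multiple of the last monomial. The
partial derivatives of $g$ vanish at $\one$, and Euler's formula gives (A).

Let $u$ be a common zero of $g^\sharp$ and the partial derivatives. The
equation $x_i\,\partial g/\partial x_i=0$ shows that, at $u$, a monomial of $g$
vanishes if and only if the next one does. Hence they all vanish. If
$u_i\neq0$, then $u_{i+1}=0$, and so $\partial g/\partial x_{i+1}$ is nonzero
at $u$. Therefore $u=0$, which proves (B).

Thus Theorem \ref{t-twist} applies with $r=0$. For instance, it applies when
$(n,d,p)$ is one of
\[
(3,3,11),\quad(3,4,61),\quad(5,3,43),\quad(5,4,547),\quad(9,3,683).
\]
\end{example}

\section{Fibrations in cubic hypersurfaces}\label{s-cubic}

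We now prove Theorem \ref{tA-cubic}. The weights come from a subset of $\F_p$
of logarithmic size in which each element is the midpoint of two others. Small
subsets of this kind are known as balanced sets; see \cite{Ned09}.

\begin{notation}\label{n-cubic}
Assume $p\neq3$. Let $\ell:=\lfloor\log_2p\rfloor+1$, and for $0\leq j\leq\ell$
set
\[
a_j:=\lfloor p/2^{\ell-j}\rfloor,\qquad b_j:=a_j+1 .
\]
Then $a_0=0$, $a_\ell=p$, and $\epsilon_j:=a_{j+1}-2a_j\in\{0,1\}$, with
$\epsilon_0=1$. Let $S\subseteq\F_p$ be the set of residues of the integers
$\pm a_j$ and $\pm b_j$ for $0\leq j<\ell$. It also contains the residues of
$\pm a_\ell$ and $\pm b_\ell$.

Take one variable $x_s$ for each $s\in S$, and let $w_s\in\Z$ be a lift of $s$.
Subscripts of variables are read modulo $p$. For $0\leq j<\ell$ and
$\eta=\pm1$, consider the semi-invariant quadrics
\begin{gather}
x_{\eta a_j}^2-x_{\eta a_{j+1}}\,x_{-\eta\epsilon_j},\label{e-qa}\\
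x_{\eta b_j}^2-x_{\eta b_{j+1}}\,x_{\eta(1-\epsilon_j)}.\label{e-qb}
\end{gather}
There are at most $4\ell$ variables, and $4\ell$ quadrics.
\end{notation}

\begin{lemma}\label{l-cubic-q}
In the setting of Notation \ref{n-cubic}, the common zeros of the quadrics
\eqref{e-qa} and \eqref{e-qb} are the scalar multiples of $\one$.
\end{lemma}

\begin{proof}
The quadrics vanish at $\one$. Let $u\neq0$ be a common zero. If
$u_{\eta a_j}\neq0$, then repeated use of \eqref{e-qa} gives
$u_0=u_{\eta a_\ell}\neq0$. If $u_{\eta b_j}\neq0$, then \eqref{e-qb} gives
$u_\eta=u_{\eta b_\ell}\neq0$, and \eqref{e-qb} for $j=0$ then gives
$u_0\neq0$. So we can rescale to get $u_0=1$.

For $j=0$, \eqref{e-qa} reads $u_1u_{-1}=1$. Induction on $j$ now yields
\[
u_{\eta a_j}=u_1^{\eta a_j},\qquad u_{\eta b_j}=u_1^{\eta b_j}
\qquad(0\leq j\leq\ell).
\]
In particular $u_1^p=u_{a_\ell}=1$. Hence $u_1=1$ and $u=\one$.
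\end{proof}

\begin{lemma}\label{l-cubic-g}
In the setting of Notation \ref{n-cubic}, there is an invariant cubic form $g$
which vanishes at $\one$ together with its partial derivatives, and which
satisfies $g^\sharp(\one)\neq0$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of exponents of all invariant cubic monomials. It
suffices to find $(c_m)\in\F_p^{\mathcal M}$ with
\[
\sum_mc_m\,m=0\ \text{ in }\F_p^S,\qquad
\sum_mc_m\frac{w\cdot m}{p}\neq0\ \text{ in }\F_p .
\]
Indeed, the partial derivatives of $g:=\sum c_mx^m$ then vanish at $\one$, and
so does $g$ by Euler's formula, as $p\neq3$.

Suppose that there is no such vector. By linear algebra, there is $v\in\Z^S$
with $(w\cdot m)/p\equiv v\cdot m\pmod p$ for all $m\in\mathcal M$. Define
$\phi\colon S\to\Z/p^2\Z$ by $\phi(s):=w_s-pv_s$. Then
\[
\phi(s)+\phi(s')+\phi(s'')=0\qquad
\text{for all }s,s',s''\in S\text{ with }s+s'+s''=0 .
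\]
Since $0\in S$ and $S=-S$, we obtain in turn $\phi(0)=0$,
$\phi(-s)=-\phi(s)$, and $\phi(s+s')=\phi(s)+\phi(s')$ whenever $s$, $s'$ and
$s+s'$ lie in $S$.

Each of $a_{j+1}$ and $b_{j+1}$ is one of $2a_j$, $a_j+b_j$, $2b_j$. By
induction, $\phi(a_j)=a_j\phi(1)$ and $\phi(b_j)=b_j\phi(1)$ for all $j$.
Taking $j=\ell$ gives $p\,\phi(1)=\phi(0)=0$. This is impossible, because
$\phi(1)\equiv1\pmod p$.
\end{proof}

\begin{theorem}\label{t-cubic}
Let $n\geq12\log_2p+10$. Then there exist a smooth projective variety $X$ and a
Mori fibre space $f\colon X\to E$ onto an elliptic curve such that every closed
fibre is a singular cubic hypersurface in $\bP^{n+1}$.
\end{theorem}

\begin{proof}
If $p\neq3$, then Lemmas \ref{l-cubic-q} and \ref{l-cubic-g} give an admissible
system of degree $3$ and size at most $12\ell\leq n+2$. If $p=3$, take
$w=(0,1)$, $g=x_0^3-x_1^3$ and $r=0$. Then $g^\sharp=-x_1^3$, and this system
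is admissible of size $2$. In both cases we conclude by Theorem \ref{t-twist}.
\end{proof}

\section{Fibrations in superexponential characteristic}\label{s-main}

The aim of this section is an admissible system of degree $d$ whose size is
only slightly larger than $\log p/\log(d-1)$ (Proposition \ref{p-adm}).

\subsection{The monomials}

\begin{notation}\label{n-main}
Fix integers $\ell,s\geq1$, $h\geq2$ and $e\geq2h$, and set $d:=3e$. Assume
that
\begin{equation}\label{e-param}
h\equiv d\pmod2,\qquad 2^h\geq(d-1)^\ell,\qquad
d<p\leq\tfrac12(d-1)^{\ell s}.
\end{equation}
Set $a:=(d-h)/2$. Then $a\geq2$, and $p$ divides none of $2$, $3$, $a$, $e$,
$d-1$.

We use the $h+s(\ell+1)$ variables
\[
z_0,\dots,z_{h-1}\qquad\text{and}\qquad
x_{j,i}\quad(1\leq j\leq s,\ 0\leq i\leq\ell),
\]
with the conventions $z_h:=x_{1,0}$ and $x_{s+1,i}:=x_{1,i}$. Given
\emph{digits} $\epsilon_{j,i}\in\{0,1\}$ for $1\leq j\leq s$ and $0\leq i<h$,
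put
\[
D_j:=\prod_{i=0}^{h-1}z_{i+\epsilon_{j,i}} .
\]
Let $\mathcal M$ be the following set of monomials of degree $d$:
\begin{align*}
Z_i&:=(z_i^2z_{i+1})^e&&(0\leq i<h),\\
B_{j,i}&:=x_{j,i}^{d-1}x_{j,i+1}&&(1\leq j\leq s,\ 0\leq i<\ell),\\
L_j&:=(x_{j,\ell}\,x_{j+1,0})^aD_j&&(1\leq j\leq s).
\end{align*}
The number of monomials equals the number of variables. A \emph{relation} is a
function $c\colon\mathcal M\to k$ such that $\sum_{x^m\in\mathcal M}c(x^m)\,m$
is the zero vector over $k$.
\end{notation}

\begin{lemma}\label{l-rel}
In the setting of Notation \ref{n-main}, let $c$ be a nonzero relation. Then
$c(B_{j,i})\neq0$ and $c(L_j)\neq0$ for all $i$ and $j$.
\end{lemma}

\begin{proof}
The exponents of the variables $x_{j,i}$ other than $x_{1,0}$ give the
equations
\begin{align*}
c(B_{j,i-1})+(d-1)\,c(B_{j,i})&=0&&(1\leq j\leq s,\ 0<i<\ell),\\
c(B_{j,\ell-1})+a\,c(L_j)&=0&&(1\leq j\leq s),\\
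a\,c(L_{j-1})+(d-1)\,c(B_{j,0})&=0&&(2\leq j\leq s).
\end{align*}
So if one of the values $c(B_{j,i})$, $c(L_j)$ is zero, they all are. In that
case, the exponents of $z_0,\dots,z_{h-1}$ give
\[
2e\,c(Z_0)=0,\qquad e\,c(Z_{i-1})+2e\,c(Z_i)=0\quad(0<i<h),
\]
and hence $c=0$.
\end{proof}

\subsection{The weights}

\begin{lemma}\label{l-weights}
In the setting of Notation \ref{n-main}, the digits and integral weights $w$
can be chosen so that
\begin{enumerate}
\item $w(z_i)=a(-2)^i$ for $0\leq i\leq h$,
\item every monomial in $\mathcal M\setminus\{L_s\}$ has weight $0$, and
\item $w(L_s)$ is divisible by $p$ but not by $p^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
First fix arbitrary digits, and set
\[
N_j:=\sum_{i=0}^{h-1}\epsilon_{j,i}(-2)^i,\qquad
\delta_j:=\sum_{i=0}^{h-1}(-2)^{i+\epsilon_{j,i}}=\sum_{i=0}^{h-1}(-2)^i-3N_j .
\]
Let $\lambda:=-(1-d)^\ell$, and define integers $\theta_1,\dots,\theta_{s+1}$
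by
\[
\theta_1:=a(-2)^h,\qquad\theta_{j+1}:=\lambda\theta_j-\delta_j .
\]
Give $z_i$ the weight $a(-2)^i$, and for $1\leq j\leq s$ give $x_{j,i}$ the
weight $(1-d)^i\theta_j$. The two rules agree on $z_h=x_{1,0}$, so (1) holds.
The monomials $Z_i$ and $B_{j,i}$ have weight $0$. Since $w(D_j)=a\delta_j$, we
have
\[
w(L_j)=a\bigl(-\lambda\theta_j+w(x_{j+1,0})+\delta_j\bigr)
=a\bigl(w(x_{j+1,0})-\theta_{j+1}\bigr).
\]
This is $0$ for $j<s$, which proves (2). For $j=s$, it gives
\[
w(L_s)=a(\theta_1-\theta_{s+1})=a(\kappa-3\Sigma),\qquad\text{where}\quad
\Sigma:=\sum_{j=1}^s\lambda^{s-j}N_j
\]
and the integer $\kappa$ does not depend on the digits.

We now vary the digits. If $I$ and $J$ are sets of consecutive integers and
$|I|=|b|$ for an integer $b\neq0$, then $I+bJ$ consists of $|I|\cdot|J|$
consecutive integers. Applying this with $b=-2$, we see that each $N_j$ ranges
over $2^h$ consecutive integers, independently of the others. By
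\eqref{e-param}, $2^h\geq|\lambda|$. Restricting each $N_j$ to $|\lambda|$
consecutive values and taking $b=\lambda$, we see that the values of $\Sigma$
include $|\lambda|^s\geq2p$ consecutive integers.

As $p\neq3$, two of these values, differing by $p$, make $\kappa-3\Sigma$
divisible by $p$. The two resulting values of $w(L_s)$ differ by $3ap$, so at
least one of them is not divisible by $p^2$. This proves (3).
\end{proof}

\subsection{Admissibility}

\begin{proposition}\label{p-adm}
In the setting of Notation \ref{n-main}, there is an admissible system of
degree $d$ and size $3h+s(\ell+3)$.
\end{proposition}

\begin{proof}
Fix digits and weights as in Lemma \ref{l-weights}.

\medskip\noindent
\textbf{Step 1.} \emph{The form $g$.}

The exponents of the monomials in $\mathcal M$ are the rows of a square matrix.
Modulo $p$, this matrix annihilates $w$, which is nonzero because $w(z_0)=a$.
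So its rows are linearly dependent, that is, there is a nonzero relation $c$.
Set
\[
g:=\sum_{M\in\mathcal M}c(M)\,M .
\]
This is a nonzero invariant form. Its partial derivatives vanish at $\one$
because $c$ is a relation, and $g(\one)=0$ by Euler's formula. By Lemmas
\ref{l-rel} and \ref{l-weights},
\begin{equation}\label{e-sharp}
g^\sharp\text{ is a nonzero scalar multiple of }L_s .
\end{equation}

\medskip\noindent
\textbf{Step 2.} \emph{The forms $q_j$.}

Since $e\geq2h$, we can form the monomial
\[
T:=(z_0^2z_1)^{e-2h}\prod_{i=0}^{h-1}(z_i^2z_{i+1})^2
\]
of degree $d$ and weight $0$. In $D_j$, the exponent of $z_i$ is at most $2$
for $i<h$ and at most $1$ for $i=h$. Hence $D_j^2$ divides $T$. Consider the
$h+s$ binomials
\begin{align}
&z_i^2-z_{i+1}z_{i+2}&&(0\leq i\leq h-2),\label{e-q1}\\
&z_{h-1}^{2e}-z_h^{2e-1}x_{1,1},\label{e-q2}\\
&x_{j,\ell}^{2a}-x_{j+1,0}^{h-1}\,x_{j+1,1}\,(T/D_j^2)&&(1\leq j\leq s).
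\label{e-q3}
\end{align}
They are homogeneous and semi-invariant. For \eqref{e-q1} this follows from
Lemma \ref{l-weights}(1). The other two are equal to
\[
\frac{Z_{h-1}-B_{1,0}}{z_h^e}\qquad\text{and}\qquad
\frac{L_j^2-B_{j+1,0}\,T}{x_{j+1,0}^{2a}\,D_j^2},
\]
where $B_{s+1,0}:=B_{1,0}$, and both numerators are invariant forms.

The degrees $2$, $2e$ and $2a$ of these binomials are at most $d-1$. Multiply
each binomial by the power of the variable in its first term that brings the
degree to $d-1$. Call the resulting forms $q_1,\dots,q_{h+s}$. They vanish at
$\one$, so (A) holds. The size of the system is
\[
h+s(\ell+1)+2(h+s)=3h+s(\ell+3).
\]

\medskip\noindent
\textbf{Step 3.} \emph{Condition \textup{(B)}.}

Let $u$ be a common zero of $g^\sharp$, the partial derivatives of $g$, and the
$q_j$. Set $c'(M):=c(M)M(u)$. For each variable $v$, the form
$v\,\partial g/\partial v$ vanishes at $u$, and this says that $c'$ is a
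relation. By \eqref{e-sharp}, $c'(L_s)=0$. Lemma \ref{l-rel} gives $c'=0$.
Applying the same lemma to $c$, we obtain $B_{j,i}(u)=0$ for all $i$ and $j$.

Suppose that $x_{j,i}(u)\neq0$ for some $i<\ell$. Then $x_{j,i+1}(u)=0$. Apart
from $B_{j,i}$, exactly one monomial of $\mathcal M$ contains $x_{j,i+1}$,
namely $B_{j,i+1}$ or $L_j$, and it does so with exponent at least $2$.
Therefore
\[
\frac{\partial g}{\partial x_{j,i+1}}(u)=c(B_{j,i})\,x_{j,i}(u)^{d-1}\neq0,
\]
a contradiction. Thus $x_{j,i}(u)=0$ whenever $i<\ell$.

In particular $z_h(u)=0$. The form obtained from \eqref{e-q2} gives
$z_{h-1}(u)=0$. Those obtained from \eqref{e-q1} then give $z_i(u)=0$ for all
$i$, by descending induction. Finally, since $h\geq2$, the second term of
\eqref{e-q3} is divisible by $x_{j+1,0}$. So the last $s$ forms give
$x_{j,\ell}(u)=0$ for all $j$. Hence $u=0$.
\end{proof}

It remains to choose the parameters.

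\begin{theorem}\label{t-main}
There are constants $C,n_0>0$, independent of $k$, with the following property.
If $n\geq n_0$ and $p\leq n^{\,n-C\sqrt{n\log n}}$, then there exist a smooth
projective variety $X$ and a Mori fibre space $f\colon X\to E$ onto an elliptic
curve such that every closed fibre is a singular hypersurface in $\bP^{n+1}$.
\end{theorem}

\begin{proof}
Let $n$ be large. If $p\leq n$, then $n\geq12\log_2p+10$ and Theorem
\ref{t-cubic} applies. Assume $p>n$, and set
\[
e:=\lfloor n/3\rfloor,\qquad d:=3e,\qquad
\ell:=\bigl\lceil\sqrt{n/\log n}\,\bigr\rceil .
\]
Let $h$ be the least integer with $h\equiv d\pmod2$ and $2^h\geq(d-1)^\ell$,
and let
\[
s:=\Bigl\lfloor\frac{n-3h}{\ell+3}\Bigr\rfloor .
\]
Both $h\leq\ell\log_2n+2$ and $s\leq n/\ell$ are $O(\sqrt{n\log n})$. For large
$n$, we therefore have $h\geq2$, $e\geq2h$ and $s\geq1$. Moreover,
\[
\ell s\geq n-3h-(\ell+3)-3s=n-O(\sqrt{n\log n}).
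\]
Since $d-1\geq n-3$ and $\ell s\leq n$, there is an absolute constant $C$ such
that
\[
\tfrac12(d-1)^{\ell s}\geq\tfrac12\Bigl(1-\frac3n\Bigr)^nn^{\ell s}
\geq n^{\,n-C\sqrt{n\log n}}
\]
for all large $n$. Also $d\leq n<p$. Hence \eqref{e-param} holds for every $p$
in the remaining range.

Proposition \ref{p-adm} provides an admissible system of degree $d\leq n$ and
size $3h+s(\ell+3)\leq n$. Now apply Theorem \ref{t-twist}.
\end{proof}

\section{Regular complete intersections in large characteristic}\label{s-upper}

Here $K$ denotes an arbitrary field of characteristic $p>0$. The argument rests
on the familiar fact that the non-smooth locus of a regular scheme has degree
divisible by $p$. For curves, it is used in this way in
\cite[Proposition 4.4]{IIL20}.

\begin{proposition}\label{p-upper}
Let $V\subseteq\bP_K^{n+c}$ be a regular complete intersection of dimension
$n\geq1$ and multidegree $(d_1,\dots,d_c)$, where $c\geq1$ and all $d_i\geq2$.
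Set $\delta:=\sum(d_i-1)$. If $V$ is not smooth over $K$, then
\[
p\leq d_1\cdots d_c\,\delta^{\,n}.
\]
\end{proposition}

\begin{proof}
The non-smooth locus is cut out in $V$ by the maximal minors of the Jacobian
matrix, which are forms of degree $\delta$. Let $Z$ be one of its irreducible
components, with the reduced structure. By (F3), the function field of $Z$ is
not separable over $K$. By (F4), $p$ divides $\deg Z$.

Let $V_0$ be an irreducible component of $V$ containing $Z$. Suppose that we
have chosen an integral closed subscheme $V_i\subseteq V$ with
$Z\subsetneq V_i$. Since $Z$ is a component of the non-smooth locus, some minor
does not vanish identically on $V_i$. Let $V_{i+1}$ be an irreducible
component, containing $Z$, of its zero set on $V_i$. Then
$\dim V_{i+1}=\dim V_i-1$, and $\deg V_{i+1}\leq\delta\deg V_i$ by B\'ezout's
theorem. We reach $Z$ after at most $n$ steps, so
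$p\leq\deg Z\leq\delta^n\deg V$.
\end{proof}

\begin{corollary}\label{c-upper}
Let $V$ be a regular Fano complete intersection of dimension $n\geq1$ over $K$
which is not smooth. Then $p\leq(2n)^n$. If $V$ is a hypersurface, then
$p\leq(n+1)n^n$. If $V$ is a cubic hypersurface, then $p\leq3\cdot2^n$.
\end{corollary}

\begin{proof}
After eliminating linear equations, we are in the situation of Proposition
\ref{p-upper}. The Fano condition means that $\delta\leq n$, and we have
$d_1\cdots d_c\leq2^\delta$. This gives the first bound. For a hypersurface of
degree $d\leq n+1$, the proposition gives $p\leq d(d-1)^n$, which implies the
other two.
\end{proof}

\begin{thebibliography}{Stacks}

\bibitem[BT22]{BT22}
F.~Bernasconi and H.~Tanaka, \emph{On del Pezzo fibrations in positive
characteristic}, J. Inst. Math. Jussieu \textbf{21} (2022); arXiv:1903.10116.

\bibitem[BM76]{BM76}
E.~Bombieri and D.~Mumford, \emph{Enriques' classification of surfaces in
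char.~$p$, III}, Invent. Math. \textbf{35} (1976), 197--232.

\bibitem[BLR90]{BLR90}
S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud, \emph{N\'eron models}, Springer,
1990.

\bibitem[FS20]{FS20}
A.~Fanelli and S.~Schr\"oer, \emph{Del Pezzo surfaces and Mori fiber spaces in
positive characteristic}, Trans. Amer. Math. Soc. \textbf{373} (2020);
arXiv:1802.08436.

\bibitem[FM26]{FM26}
P.~Fong and M.~Maccan, \emph{Isotrivial elliptic surfaces in positive
characteristic}, Doc. Math. \textbf{31} (2026), 311--353.

\bibitem[GL13]{GL13}
V.~Gonz\'alez-Aguilera and A.~Liendo, \emph{On the order of an automorphism of
a smooth hypersurface}, Israel J. Math. \textbf{197} (2013); arXiv:1102.3443.

\bibitem[SGA2]{SGA2}
A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et
th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem[IIL20]{IIL20}
K.~Ito, T.~Ito, and C.~Liedtke, \emph{Deformations of rational curves in
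positive characteristic}, J. Reine Angew. Math. \textbf{769} (2020);
arXiv:1803.04448.

\bibitem[JW21]{JW21}
L.~Ji and J.~Waldron, \emph{Structure of geometrically non-reduced varieties},
Trans. Amer. Math. Soc. \textbf{374} (2021); arXiv:1909.04014.

\bibitem[Jou83]{Jou83}
J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progress in
Mathematics, vol.~42, Birkh\"auser, 1983.

\bibitem[Ned09]{Ned09}
Z.~Nedev, \emph{An algorithm for finding a nearly minimal balanced set in
$\F_p$}, Math. Comp. \textbf{78} (2009).

\bibitem[PW22]{PW22}
Zs.~Patakfalvi and J.~Waldron, \emph{Singularities of general fibers and the
LMMP}, Amer. J. Math. \textbf{144} (2022); arXiv:1708.04268.

\bibitem[Sch10]{Sch10}
S.~Schr\"oer, \emph{On fibrations whose geometric fibers are nonreduced},
Nagoya Math. J. \textbf{200} (2010), 35--57.

\bibitem[Stacks]{Stacks}
The Stacks Project Authors, \emph{The Stacks Project},
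\url{https://stacks.math.columbia.edu}.

\bibitem[Tat52]{Tat52}
J.~Tate, \emph{Genus change in inseparable extensions of function fields},
Proc. Amer. Math. Soc. \textbf{3} (1952), 400--406.

\end{thebibliography}

\end{document}
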